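\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qe}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\bp}{\mathbf p}
\newcommand{\M}{\mathsf M}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\begin{document}
\title[Connected sums as minimal hypersurfaces]{Connected sums of products of spheres as minimal hypersurfaces in spheres of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$ and every sufficiently large $k$, we construct an embedded minimal hypersurface in the round sphere $\Sp^{n+1}$ diffeomorphic to $\#^k(S^1\times S^{n-1})$. We also show that every $n$-dimensional connected sum of products of two spheres is a connected summand of another such sum which embeds minimally in $\Sp^{n+1}$. These hypersurfaces have area less than twice that of the equator. They are found by maximizing area over the positions of a large number of necks. By a separate argument, we embed $\#^k(S^2\times S^2)$ minimally in $\Sp^5$, and $\#^k(S^3\times S^3)$ in $\Sp^7$, for every $k\ge1$.
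\end{abstract}
\maketitle

\section{Introduction}
Lawson \cite{La} proved that every closed orientable surface embeds minimally in $\Sp^3$. Much less is known about the topology of embedded minimal hypersurfaces in $\Sp^{n+1}$ for $n\ge3$. The equivariant ODE method of Hsiang--Lawson \cite{HL} gives many examples, but their topology is simple. Recent ones are the hypertori of Carlotto--Schulz \cite{CS} and the products of Firester--Tsiamis \cite{FT} and Lai--Wei \cite{LW}. Hsiang posed the following problem.

\begin{qe}[\cite{Hs}, Problem 6]\label{q}
Is every connected sum of products of spheres diffeomorphic to a closed embedded minimal hypersurface of $\Sp^{n+1}$?
\end{qe}

Kapouleas--Zou \cite{KZ} realized $\#^{j^2-1}(S^1\times S^2)$ in $\Sp^4$ for large $j$ by doubling the equator. Ko \cite{Ko} carried out an equivariant min-max construction proposed by Pitts and Rubinstein. For large $g$, it realizes $\#^k(S^1\times S^{n-1})$ with $k=2g$ when $n+1=5,6$, and with an undetermined $k\in\{2g,2g+2\}$ when $n+1=4,7$. Wang \cite{Wa} used the min-max theory of Wang--Wang--Zhou \cite{WWZ} to find infinitely many circle bundles and Seifert manifolds in $\Sp^4$. Kapouleas has announced doublings of the equator in all dimensions (see the introduction of \cite{KZ}); we have not seen that construction.

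\subsection{Main Results}
Our first theorem removes from the existence result of \cite{Ko} the restriction on the dimension, the restriction on the parity of $k$, and the ambiguity in the topological type.

\begin{thm}\label{A}
For every $n\ge3$ there is $k_0(n)$ such that, for every $k\ge k_0(n)$, the sphere $\Sp^{n+1}$ contains a smooth closed embedded minimal hypersurface diffeomorphic to $\#^k(S^1\times S^{n-1})$. Its area is less than $2|\Sp^n|$ and its symmetry group is finite.
\end{thm}

Apart from the last assertion, this is the case $s=0$ of the next theorem, which also produces the other products of two spheres.

\begin{thm}\label{B}
Let $n\ge3$ and $s\ge0$, and let $q_1,\dots,q_s$ be positive integers whose sum $q$ satisfies $2q+2\le n$. Put $q_I=\sum_{j\in I}q_j$ and
\[
\mathcal Y=\mathop{\#}_{\emptyset\ne I\subset\{1,\dots,s\}}\big(S^{q_I+1}\times S^{n-q_I-1}\big),
\]
with $\mathcal Y=S^n$ if $s=0$. For every sufficiently large $N$ there is a smooth closed embedded minimal hypersurface $\Sigma_N\subset\Sp^{n+1}$ diffeomorphic to
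\[
\big(\#^N\mathcal Y\big)\ \#\ \big(\#^{N-1}(S^1\times S^{n-1})\big).
\]
As $N\to\infty$, $\Sigma_N$ converges as a varifold to the equator with multiplicity two, and
$|\Sigma_N|=2|\Sp^n|-(c+o(1))N^{-2/(n-q-2)}$ for a constant $c>0$.
\end{thm}

For example, $s=1$ gives $\mathcal Y=S^p\times S^{n-p}$ for any $2\le p\le n/2$. If $s=\lfloor n/2\rfloor-1$ and all $q_j=1$, each of these products occurs in $\mathcal Y$. This proves the following.

\begin{cor}\label{C}
Let $M^n$, $n\ge3$, be any connected sum of products of two spheres. There is another such sum $M'$ such that $M\#M'$ embeds minimally in $\Sp^{n+1}$ with area less than $2|\Sp^n|$. In particular, under this area bound the Betti numbers $b_1,\dots,b_{n-1}$ can all be made arbitrarily large at once.
\end{cor}

In two dimensions we obtain simply connected examples, with no additional summands and no largeness assumption.

\begin{thm}\label{D}
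For $p\in\{2,3\}$ and every $k\ge1$, the manifold $\#^k(S^p\times S^p)$ embeds minimally in $\Sp^{2p+1}$.
\end{thm}

Thus Question \ref{q} has a positive answer for all simply connected sums in $\Sp^5$ and all $2$-connected sums in $\Sp^7$.

\subsection{Outline of the proof}
To prove Theorem \ref{B}, we join two graphs over the equator by $N$ catenoidal necks placed along orbits of $\prod O(q_j+1)$. This follows the doubling methodology of Kapouleas \cite{Ka,KZ}. The idea of locating the necks by a Coulomb-type extremal problem is due to Chu--Stern \cite{ChS}. They doubled index one surfaces in generic $3$-manifolds, using the genericity to make the extremal configuration nondegenerate, and suggested extending their method to higher dimensions.

Our metric is fixed, so we need an argument that does not use nondegeneracy of the configuration. For every sufficiently spread configuration we solve the minimal hypersurface equation up to one Lagrange multiplier per neck, with estimates independent of $N$. We then maximize the exact area of the resulting hypersurface. This is a variational Lyapunov--Schmidt reduction, as in the study of solutions with many peaks \cite{LNW}. The main point is that the maximum is interior. We show that a crowded neck can be moved to a place where the area is larger. For this we combine a potential-theoretic separation argument, in the spirit of \cite{Da}, with Ekeland's penalization \cite{Ek}, which absorbs the error terms.

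Theorem \ref{D} is an equivariant version of Lawson's Plateau and reflection construction \cite{La}. The boundary now has conical singularities, and we have to show that the reflected hypersurface is smooth there.

\subsection{Further discussion}
We do not settle Question \ref{q}. The threshold $k_0(n)$ is not effective, we cannot dispense with $M'$ in Corollary \ref{C}, and we do not treat products of three or more spheres. Our hypersurfaces are different from those of \cite{Ko}, so we do not decide which of the two types occurs in that construction. The proof of Theorem \ref{D} uses the instability of the cone over $S^{p-1}\times S^{p-1}$, which fails for $p\ge4$.

\subsection{Organization}
Section 2 describes the orbit space and the limiting problem. Section 3 constructs hypersurfaces with prescribed necks, and Section 4 maximizes their area. Section 5 identifies the topology and proves Theorems \ref{A} and \ref{B}. Section 6 proves Theorem \ref{D}.

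\section{The orbit space and the limiting problem}
\subsection{The orbit space}
Fix the data of Theorem \ref{B} and put $m=n-q$. Then $m\ge3$ and $s<m$. The group $G=\prod O(q_j+1)$ acts on $\R^{n+1}=\prod\R^{q_j+1}\times\R^{m+1-s}$. The orbit space of $\Sp^n$ and the $q$-volume of the orbits are
\[
P=\{y\in\Sp^m: y_1,\dots,y_s\ge0\},\qquad w(y)=\prod_j|\Sp^{q_j}|\,y_j^{q_j}.
\]
For $s=0$ we have $P=\Sp^n$ and $w=1$. We identify invariant functions on $\Sp^n$ with functions on $P$, so that $\int_{\Sp^n}f=\int_Pfw\,dy$ and $\Delta f=w^{-1}\dv(w\nabla f)$. We also identify a function $f$ with the measure $f\,dy$. The Jacobi operator of the equator is $L=\Delta+n$.

Let $t$ be the signed distance from the equator in $\Sp^{n+1}$. Away from the poles, the orbit space of $\Sp^{n+1}$ is $P\times(-\frac\pi2,\frac\pi2)\subset\Sp^{m+1}$. An invariant hypersurface $\Sigma$ with quotient $\Sigma'$ has area $\int_{\Sigma'}W$, where $W=w\cos^qt$.

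The operator $\cG=(1-\Delta)^{-1}$ acts by $\cG\mu(y)=\int_P\cG(y,y')\,d\mu(y')$, where the kernel is the integral of the Green function of $\Sp^n$ over the orbit $y'$. Every orbit has $q$-volume at most $Cr^q$ in each ball of radius $r$. Hence the kernel, which is continuous off the diagonal, satisfies
\begin{equation}\label{green}
0\le\cG(y,y')\le Cd(y,y')^{2-m},\qquad|\nabla_y\cG(y,y')|\le Cd(y,y')^{1-m}.
\end{equation}

\subsection{The equilibrium distribution of necks}
If the necks have distribution $\mu$, the normalized height $v$ of the upper graph will solve
\begin{equation}\label{log}
Lv=v^{m-1}\mu,\qquad\text{that is,}\qquad \Psi_\mu(v):=v-\cG\big((n+1)v-v^{m-1}\mu\big)=0.
\end{equation}
The corresponding energy is
\[
I_\mu(f)=Q(f)+\frac2m\int_Pw|f|^m\,d\mu,\qquad Q(f)=\int_{\Sp^n}|\nabla f|^2-nf^2.
\]

\begin{lem}\label{equil}
There are a positive $v_*\in C^1$ and a bounded function $\mu_*\ge0$ satisfying \eqref{log}, such that $wv_*^m\le1$ with equality on $\spt\mu_*$. Moreover $\M:=\int_P\mu_*\,dy>0$.
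\end{lem}
\begin{proof}
If $s=0$, take $v_*=1$ and $\mu_*=n$. In general, minimize $Q$ over invariant $f\in H^1(\Sp^n)$ with $|f|\le\psi:=w^{-1/m}$. The Sobolev inequality gives
\[
\int f^2\le C_\delta+C|\{w<\delta\}|^{2/n}\|f\|_{H^1}^2,
\]
so $Q$ is coercive on this set. Thus there is a minimizer $v_*\ge0$. It is not zero, because $Q<0$ on small positive constants. It satisfies $Lv_*\ge0$, so it is bounded. The obstacle $\psi$ is therefore inactive near $\{w=0\}$, and it is smooth elsewhere.

By the regularity theory of the obstacle problem \cite[Chapter IV]{KS}, $v_*\in W^{2,j}$ for all $j<\infty$. We have $Lv_*=0$ off the contact set and $Lv_*=L\psi$ almost everywhere on it. The strong maximum principle gives $v_*>0$. Put $\mu_*=v_*^{1-m}Lv_*$. It is not zero, since $\int Lv_*=n\int v_*>0$.
\end{proof}

For large $\Lambda$, let $\mathfrak M\ni\mu_*$ be the set of nonnegative measures on $P$ with $\mu(B_r)\le\Lambda r^{m-1}$ for all open balls. It is compact for the bounded Lipschitz distance $\mathbf d$, which metrizes weak convergence.

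\begin{lem}\label{macro}
For $\mu$ in a neighborhood $\mathcal N$ of $\mu_*$ in $\mathfrak M$, equation \eqref{log} has a solution $v_\mu\in C^{0,1/4}$, depending continuously on $\mu$, with $v_{\mu_*}=v_*$ and $v_*/2\le v_\mu\le2v_*$. Moreover:
\begin{enumerate}
\item If $T_\mu f=\cG\big((n+1)f-(m-1)v_\mu^{m-2}f\mu\big)$, then $\|f\|_{C^0}\le C\|f-T_\mu f\|_{C^0}$.
\item $\|v_{\mu'}-v_\mu\|_{C^{0,1/4}}\le C\|\Psi_\mu(v_{\mu'})\|_{C^{0,1/4}}$ for $\mu,\mu'\in\mathcal N$.
\item The function $J(\mu)=I_\mu(v_\mu)$ is continuous. If $\mu(P)=\M$ and $\mu\ne\mu_*$, then $J(\mu)<J(\mu_*)=-(1-\frac2m)\M$.
\end{enumerate}
\end{lem}
\begin{proof}
On $\mathfrak M$ we have $\int d(y,y')^{3/2-m}d\mu(y')\le C$. By \eqref{green}, $\|\cG(f\mu)\|_{C^{0,1/2}}\le C\|f\|_{C^0}$, and $(\mu,f)\mapsto\cG(f\mu)$ is continuous from $\mathfrak M\times C^0$ to $C^{0,1/4}$. The unit ball of $C^{0,1/4}$ is precompact in $C^0$. Hence, on $C^{0,1/4}$, both $\Psi_\mu(v)$ and its derivative in $v$ are norm continuous in $(\mu,v)$.

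A positive continuous solution $v$ of \eqref{log} lies in $H^1$, since $\cG\mu$ is bounded. Testing the equation with $f^2/v$, for $f\in H^1\cap C^0$, gives
\begin{equation}\label{picone}
Q(f)+\int_Pwv^{m-2}f^2\,d\mu=\int_{\Sp^n}v^2|\nabla(f/v)|^2.
\end{equation}
If $f=T_{\mu_*}f$, then for $(v,\mu)=(v_*,\mu_*)$ the left side equals $-(m-2)\int wv_*^{m-2}f^2d\mu_*$. This forces $f=0$. As $T_{\mu_*}$ is compact, $1-T_{\mu_*}$ is invertible. The implicit function theorem now gives $v_\mu$, statement (2), and a uniform bound for $(1-T_\mu)^{-1}$ on $C^{0,1/4}$. Statement (1) follows from $(1-T_\mu)^{-1}=1+(1-T_\mu)^{-1}T_\mu$.

By \eqref{picone}, $J(\mu)=-(1-\frac2m)\int wv_\mu^md\mu$, which is continuous. With $v=v_\mu$, the same identity gives
\[
I_\mu(v_*)-J(\mu)=\int_{\Sp^n}v^2|\nabla(v_*/v)|^2+\int_P\Big(\tfrac2mv_*^m+(1-\tfrac2m)v^m-v^{m-2}v_*^2\Big)w\,d\mu.
\]
By Young's inequality this is nonnegative. It vanishes only if $v=v_*$, and then $w\mu=w\mu_*$. If $\mu(P)=\M$, we also have $I_\mu(v_*)\le Q(v_*)+\frac2m\M=J(\mu_*)$. This proves (3).
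\end{proof}

\subsection{The catenoid}
Let $\Delta_0$ be the Laplacian of $\R^m$, and let $\Gamma(r)=r^{2-m}/((m-2)|\Sp^{m-1}|)$. Let $\cC=\{t=\pm F(|x|)\}\subset\R^m\times\R$ be the catenoid asymptotic to $t=\pm1$, and let $r_0$ be its waist radius. Then $F'=((r/r_0)^{2m-2}-1)^{-1/2}$, so
\begin{equation}\label{cat}
F(r)=1-\kappa\Gamma(r)+O(r^{4-3m}),\qquad\kappa=|\Sp^{m-1}|r_0^{m-1}.
\end{equation}
This expansion can be differentiated. The divergence theorem, applied to the position vector on $\cC$, gives
\begin{equation}\label{catarea}
|\cC\cap\{|x|\le\lambda\}|=\frac2m|\Sp^{m-1}|\lambda^{m-1}\frac{\lambda+FF'}{\sqrt{1+F'^2}}=2|B_\lambda|+\frac{2\kappa}m+o(1)\quad(\lambda\to\infty).
\end{equation}
Let $\nu$ be the unit normal pointing out of $\{|t|<F\}$, and let $\mathcal J$ be the Jacobi operator of $\cC$. The next lemma is standard (cf.\ \cite{FP}).

\begin{lem}\label{jac}
Let $\zeta(x)=\chi_0(|x|)x$, where $\chi_0\ge0$ is smooth, compactly supported, and positive at $r_0$. Suppose that $\psi$ is bounded and even in $t$, that $\mathcal J\psi=a\cdot\zeta$ with $a\in\R^m$, and that $\int_\cC\psi\zeta=0$. Then $a=0$ and $\psi$ is a multiple of the dilation field $(x,t)\cdot\nu$.
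\end{lem}
\begin{proof}
The horizontal part of $\nu$ is $-\varphi\,x/|x|$, where $\varphi=(r_0/|x|)^{m-1}$. Integrate the equation against the Jacobi field $a\cdot\nu$. The boundary terms tend to zero, so $\int(a\cdot\zeta)(a\cdot\nu)=0$, and $a=0$.

Now expand $\psi$ in spherical harmonics. In each degree, the even solutions of the resulting ODE form a one-dimensional space. In degree $0$ we get the dilation field. In degree $1$ we get the horizontal translations, which the orthogonality condition excludes. In degree $j\ge2$, a bounded solution is $O(|x|^{2-m-j})$. Its quotient by $\varphi$ thus tends to zero at both ends, and vanishes by the maximum principle.
\end{proof}

\section{Hypersurfaces with prescribed necks}
\subsection{Configurations}
Let $\theta>0$ be a small constant, to be fixed in Proposition \ref{max}. Define $h,\rho,\ell,\eta$ by
\[
\kappa h^{m-2}=\M/N,\qquad\rho=\theta N^{-1/(m-1)},\qquad\ell=|\log h|,\qquad\eta=h^{1/(2m)}.
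\]
Thus $\rho^{m-1}\asymp h^{m-2}$. In particular $\rho\le Ch^{1/2}$ and $h/\rho\asymp h^{1/(m-1)}$. We always take $N$ large. Constants $C,c$ may depend on $\theta$ but not on $N$, and all estimates are uniform in the configuration and in the index of the neck.

Fix a smooth radial probability density $\beta$ with compact support in the open unit ball of $\R^m$. For $\bp=(p_1,\dots,p_N)\in P^N$ put
\[
r_i=d(\cdot,p_i),\qquad\beta_i=\rho^{-m}\beta(r_i/\rho),\qquad\mu_\bp=\frac\M N\sum_i\beta_i.
\]
We say that $\bp$ is \emph{$A$-spread} if
\[
\operatorname{diam}\{p_i:i\in I\}\ge A\rho\,(|I|-1)^{1/(m-1)}\qquad\text{whenever }|I|\ge2.
\]
Suppose $\bp$ is $4$-spread. Then the balls $B_{2\rho}(p_i)$ are disjoint, and a ball of radius $\delta\ge\rho$ contains at most $C(\delta/\rho)^{m-1}$ of the points. Summing over dyadic annuli, we get at each point of $P$
\begin{equation}\label{sums}
\sum_{r_i\ge\rho}(h/r_i)^{m-1}\le Ch\ell,\qquad\sum_{\rho\le r_i\le\delta}(h/r_i)^{m-2}\le C\delta.
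\end{equation}
Since also $\mu_\bp\le C/\rho$, we can fix $\Lambda=\Lambda(\theta)$ so that $\mu_\bp\in\mathfrak M$ for all such $\bp$. Choose $\epsilon>0$ so that $\mathcal N$ contains the $3\epsilon$-ball about $\mu_*$, and put $w_0=\frac14(\max v_*)^{-m}$. Define
\begin{align*}
\cU&=\{\bp:\ \text{$4$-spread with strict inequalities},\ w(p_i)>w_0/2,\ \mathbf d(\mu_\bp,\mu_*)<2\epsilon\},\\
\cK&=\{\bp:\ \text{$20$-spread},\ w(p_i)\ge w_0,\ \mathbf d(\mu_\bp,\mu_*)\le\epsilon\}.
\end{align*}
The set $\cU$ is open and $\cK\subset\cU$ is compact.

Fix $\bp\in\cU$ and write $v=v_{\mu_\bp}$. This function is smooth and depends smoothly on $\bp$. By \eqref{green} and \eqref{sums}, $\int|\nabla_y\cG|\,d\mu_\bp\le C\ell$. Together with interior estimates at scale $\rho$, this gives
\begin{equation}\label{dv}
|\nabla^jv|\le C_j\ell\rho^{1-j}\qquad(j\ge1).
\end{equation}

\subsection{The initial hypersurface}
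Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and fix $R>4r_0\max v_*$. Near $p_i$ we use normal coordinates $x$ of $P$. Let $\Gamma_\rho=\Gamma*(\rho^{-m}\beta(\cdot/\rho))$, which equals $\Gamma$ for $|x|\ge\rho$. Put $\tau_i=hv(p_i)$ and
\[
F_i=\tau_iF(r_i/\tau_i),\qquad E_i=F_i-\tau_i+\kappa\tau_i^{m-1}\Gamma,\qquad e_i=hv-\tau_i+\kappa\tau_i^{m-1}\Gamma_\rho.
\]
On $B_{2\rho}(p_i)$ we have $|e_i|\le Ch(\ell r_i+\rho)$ and $|\nabla^je_i|\le C_jh\ell\rho^{1-j}$ for $j\ge1$. For $r_i\ge Rh$ we have $|\nabla^jE_i|\le C_j(h/r_i)^{3m-3}r_i^{1-j}$. Define
\[
u_0=F_i+\big(1-\chi(r_i/Rh)\big)e_i-\big(1-\chi(r_i/\rho)\big)E_i\qquad\text{on }\{r_0\tau_i\le r_i\le2\rho\},
\]
and $u_0=hv$ outside the balls $B_{2\rho}(p_i)$. The two definitions match smoothly. Thus $\Sigma_0=\{t=\pm u_0\}$ is a smooth closed embedded hypersurface of $\Sp^{n+1}$. Where $r_i\le Rh$, its quotient is exactly $\tau_i\cC$ in the coordinates $(x,t)$.

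Fix an $O(m)\times\mathbb Z_2$-equivariant vector field $Y$ along $\cC$, with $Y\cdot\nu>0$ and with $Y=\pm\partial_t$ for $|x|\ge2r_0$. Transfer it to each neck, and extend it by $\pm\partial_t$ to the rest of $\Sigma_0$. All functions on $\Sigma_0$ will be $G$-invariant and even in $t$. For such a function $\phi$, let $\Sigma_\phi$ be obtained by displacing $\Sigma_0$ by $\phi Y$ in the above coordinates.

On $\Sigma_0$ we use the weights
\[
r=\min(\rho,r_1,\dots,r_N),\qquad\gamma=h\ell+(h/r)^{m-1},\qquad\omega=h+h^{-1}\sum_i(h/r_i)^{m+1/2}.
\]
Let $|f|_j(z)$ be the scale-invariant $C^{j,1/2}$ norm of $f$ on the ball of radius $r(z)/10$ about $z$. Define
\[
\|\phi\|=\sup\Big(\frac{|\phi|}h+\frac{|\nabla\phi|_1}\gamma\Big),\qquad\|f\|'=\sup\frac{|f|_0}\omega.
\]
In this section, $f=O(b)$ means $|f|_0\le Cb$. Since $ch\le r\le\rho$, the definitions and \eqref{sums} give
\begin{equation}\label{weights}
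r\omega\le C\gamma,\qquad\gamma^2/r\le C\ell^2\omega,\qquad\gamma^3/r\le C(h/r)\omega.
\end{equation}
Extend $\omega$ by zero to the holes $\{r_i<r_0\tau_i\}$. For $j=1,2$, the integral of $d(y,\cdot)^{j-m}$ against the $i$-th summand of $\omega$ is at most $Ch^{m-1}(h+r_i(y))^{j-m}$. Hence \eqref{sums} gives
\begin{equation}\label{pot}
\cG\omega\le Ch,\qquad\int_P|\nabla_y\cG(y,y')|\,\omega(y')\,dy'\le C\gamma(y).
\end{equation}

We choose the sign of the mean curvature so that an upper graph $t=u$ has
\[
H=Lu+\mathcal R(u),\qquad\mathcal R(u)=A(u,\nabla u)\cdot\nabla^2u+B(u,\nabla u).
\]
As $H$ is odd in $u$, the smooth functions $A$ and $B$ vanish at $(0,0)$ to second and third order respectively. The coefficient $A(0,\cdot)$ is the Euclidean one. On $\{r\ge Rh\}$ we have $|u_0|\le Ch$ and $|\nabla u_0|_1\le C\gamma$. So on this region, for $\|\phi\|\le1$,
\begin{equation}\label{cubic}
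\mathcal R(u_0+\phi)=O(\gamma^3/r)=O\big((h/r)\omega\big).
\end{equation}
The same bound holds for the first two derivatives in $\phi$, in directions of norm one.

\begin{lem}\label{err}
$\|H(\Sigma_0)\|'\le C\eta$.
\end{lem}
\begin{proof}
Where $r_i\le3Rh$, rescale by $1/h$. The hypersurface is then $C\rho$-close to a catenoid, and the metric and $W/w(p_i)$ are $Ch$-close to the flat metric and to $1$. So $H=O(\rho/h)=O(\rho\omega)$. Outside the balls $B_{2\rho}(p_i)$ we have $Lu_0=0$, and \eqref{cubic} gives $H=O((h/\rho)\omega)$.

Where $2Rh\le r_i\le2\rho$, we have $u_0=hv+\kappa\tau_i^{m-1}(\Gamma_\rho-\Gamma)+\chi(r_i/\rho)E_i$. By \eqref{log} and \eqref{dv},
\[
L(hv)+\kappa\tau_i^{m-1}\Delta_0(\Gamma_\rho-\Gamma)=\kappa h^{m-1}\big(v^{m-1}-v(p_i)^{m-1}\big)\beta_i=O(h\ell).
\]
Applying $L-\Delta_0$ to the radial terms of $u_0$ gives $O(\gamma)$. Therefore
\[
H=\Delta_0\big(\chi(r_i/\rho)E_i\big)+\mathcal R(u_0)+O(\gamma).
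\]
In this region $\gamma/\omega\le C\ell\rho^{3/2}h^{-1/2}\le C\ell h^{1/4}$. For $r_i\ge\rho/2$, the first two terms are $O((h/\rho)\omega)$. For $r_i\le\rho$, we have $u_0=F_i+e_i$ and $\Delta_0E_i=\Delta_0F_i$. Since $F_i$ solves the Euclidean minimal surface equation, the first two terms add up to $O(h\ell\gamma^2/r+\gamma^3)=O(h\ell^3\omega)$. All these errors are $O(\eta\omega)$.
\end{proof}

\subsection{The linearized problem}
Let $\zeta_i=\chi(r_i/Rh)\,x/h$, a function with values in $T_{p_i}P$. Let $\Omega_\phi\subset\Sp^{m+1}$ be the quotient of the thin region enclosed by $\Sigma_\phi$. We fix the positions of the necks by requiring that
\[
b_i(\phi):=h^{-m-1}\int_{\Omega_\phi}\zeta_i
\]
vanish, where the integral uses the unweighted volume of $\Sp^{m+1}$. For $a=(a_i)\in\prod T_{p_i}P$ put
\[
\mathcal F(\phi,a)=\Big(H(\Sigma_\phi)-\sum_i\frac{a_i\cdot\zeta_i}{hW},\ b_1(\phi),\dots,b_N(\phi)\Big),
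\]
with $\zeta_i$ and $W$ evaluated on $\Sigma_\phi$. We use the norm $\|\phi\|+\max|a_i|$ on the source and $\|f\|'+\max|b_i|$ on the target.

\begin{prop}\label{lin}
$D\mathcal F(0)$ is invertible, and its inverse has norm at most $C$.
\end{prop}
\begin{proof}
The operator is Fredholm of index zero, so it suffices to prove an a priori estimate. Let $D\mathcal F(0)(\phi,a)=(f,b)$. By \eqref{cubic},
\begin{equation}\label{outer}
L\phi=f+O\big((h/r)\,\omega\,\|\phi\|\big)\qquad\text{on }\{r\ge2Rh\}.
\end{equation}
For $\lambda\ge2R$ write $\chi_i=\chi(r_i/\lambda h)$.

\emph{Step 1: $\|\phi\|+\max|a_i|\le C\Theta$, where $\Theta=h^{-1}\sup|\phi|+\|f\|'$.}
Testing the equation against $\zeta_i$ and integrating by parts gives $|a_i|\le C\Theta$. Schauder estimates then bound the part of $\|\phi\|$ coming from $\{r\le4\lambda h\}$ by $C_\lambda\Theta$. Regard $\tilde\phi=(1-\sum\chi_i)\phi$ as a function on $P$, and put $\Theta'=C_\lambda\Theta+\|\phi\|/\lambda$. By \eqref{outer}, $L\tilde\phi=O(\Theta'\omega)$. Since $\tilde\phi=\cG((n+1)\tilde\phi-L\tilde\phi)$, estimate \eqref{pot} gives $|\nabla\tilde\phi|\le C\Theta'\gamma$. Schauder estimates at scale $r$, with $r\omega\le C\gamma$, improve this to $|\nabla\tilde\phi|_1\le C\Theta'\gamma$. Hence $\|\phi\|\le C\Theta'$ with $C$ independent of $\lambda$, and a large fixed $\lambda$ proves the claim.

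Suppose now that the proposition fails. Then along a sequence $N\to\infty$ there are solutions with $\|\phi\|+\max|a_i|=1$ and $(f,b)\to0$. We will show that $\sup|\phi|=o(h)$, which contradicts Step 1.

\emph{Step 2: the necks.}
Choose any index $i$ for each $N$, and rescale by $1/h$ about $p_i$. A subsequence of $h^{-1}\phi\,Y\cdot\nu$ converges in $C^2_{\rm loc}$, on a dilate of $\cC$, to a function as in Lemma \ref{jac}. So there are bounded numbers $c_i$ such that $\phi/h$ differs by $o(1)$ from $c_i$ times the displacement induced by dilation. This holds on each compact set in the rescaled coordinates, uniformly in $i$. Choose $\lambda=\lambda_N\to\infty$, with $\lambda\le\ell$, so slowly that the difference is $o(\lambda^{-m})$ in $C^2$ on $\{r_i\le2\lambda h\}$. On the upper graph, in the rescaled coordinates, the dilation displacement is
\begin{equation}\label{dil}
\partial_\tau\big[\tau F(|x|/\tau)\big]_{\tau=v(p_i)}=1-(m-1)\kappa v(p_i)^{m-2}\Gamma(|x|)+O(|x|^{4-3m}).
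\end{equation}

\emph{Step 3: the graph.}
Define $g=(1-\sum\chi_i)\phi/h+\sum c_i\chi_i$ on $P$, and let $D_i=B_{2\lambda h}(p_i)$. Outside the $D_i$, equation \eqref{outer} gives $|Lg|\le o(1)\omega/h$. On $D_i$, expansion \eqref{dil} and the divergence theorem give
\[
|Lg|\le Ch^{-2}\lambda^{-m},\qquad\int_{D_i}Lg\,dy=\frac\M N\big((m-1)v(p_i)^{m-2}c_i+o(1)\big).
\]
Integrating $|\nabla\phi|\le C\gamma$ radially shows that $g=c_i+o(1)$ on all of $B_\rho(p_i)$. Consequently
\[
\sigma_i=1_{D_i}Lg-(m-1)\frac\M Nv^{m-2}g\beta_i
\]
is supported in $B_\rho(p_i)$, has $L^1$ norm at most $C/N$, and has integral $o(1/N)$.

By \eqref{green}, $|\cG\sigma_i|\le C(\lambda^{2-m}+\rho)$ everywhere, and $|\cG\sigma_i|\le C(h/r_i)^{m-2}$ where $r_i\ge2\rho$. For fixed $\delta>0$, the continuity of the kernel gives $\cG\sigma_i=o(1/N)$ where $r_i\ge\delta$. At each point at most one index has $r_i<2\rho$, so \eqref{sums} yields $\sum|\cG\sigma_i|\le C\delta+o(1)$. Since $\delta$ is arbitrary, this and \eqref{pot} give
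\[
g-T_{\mu_\bp}g=-\sum_i\cG\sigma_i-\cG\big(1_{P\setminus\bigcup D_i}Lg\big)\longrightarrow0\quad\text{uniformly}.
\]
By Lemma \ref{macro}(1), $g\to0$ uniformly. Hence $\max|c_i|\to0$, and $\sup|\phi|=o(h)$.
\end{proof}

\begin{prop}\label{solve}
For each $\bp\in\cU$ the equation $\mathcal F(\phi,a)=0$ has a solution with $\|\phi\|+\max|a_i|\le C\eta$. The hypersurface $\Sigma(\bp)=\Sigma_\phi$ is smooth, embedded and diffeomorphic to $\Sigma_0$, and it depends differentiably on $\bp$.
\end{prop}
\begin{proof}
The catenoid is rotationally symmetric and $|e_i|\le Ch\rho$ on $\spt\zeta_i$, so $|b_i(0)|\le C\rho$. With Lemma \ref{err}, this bounds the norm of $\mathcal F(0)$ by $C\eta$. The second derivative of $\mathcal F$ is bounded by $C$ on a ball of fixed radius. This follows from \eqref{cubic} on the graphs and from rescaling on the necks. The contraction principle and Proposition \ref{lin} give the solution, which is unique in a ball of fixed radius.

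We have $u_0+\phi\ge ch$ on $\{r\ge Rh\}$, and the rescaled necks are $C^2$-close to catenoids. So $\Sigma_\phi$ is embedded. It is smooth by elliptic regularity. Finally, identify the initial hypersurfaces for nearby $\bp$ by a smooth family of equivariant diffeomorphisms. Then $\mathcal F$ is smooth in $(\bp,\phi,a)$, and the implicit function theorem and uniqueness give $C^1$ dependence on $\bp$.
\end{proof}

\section{Maximizing the area}
\subsection{The area and its derivative}
Write $\Sigma=\Sigma(\bp)$, $u=u_0+\phi$ and $\cA(\bp)=|\Sigma|$. The rescaled necks converge to catenoids uniformly. By \eqref{catarea}, we can therefore choose $\lambda=\lambda_N\to\infty$, with $\lambda\le\ell$, so that
\begin{equation}\label{neckarea}
\int_{\Sigma'\cap\{r_i\le\lambda h\}}f\cos^qt-2\int_{B_{\lambda h}(p_i)}f\,dy=\frac{2\kappa}mf(p_i)\tau_i^m+o(h^m)
\end{equation}
for functions $f$ on $P$ with bounded $C^1$ norm. On $\{r\ge\lambda h\}$, the two graphs together have area element $\mathcal D\,w\,dy$, where
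\begin{equation}\label{dens}
\mathcal D=2\cos^{n-1}u\,\sqrt{\cos^2u+|\nabla u|^2}=2+|\nabla u|^2-nu^2+O(\gamma^4).
\end{equation}

\begin{lem}\label{area}
$\cA(\bp)=2|\Sp^n|+h^2\big(J(\mu_\bp)+o(1)\big)$.
\end{lem}
\begin{proof}
Summing \eqref{neckarea} over $i$ with $f=w$ gives $h^2(\frac2m\int wv^md\mu_\bp+o(1))$. On $\{r\ge\lambda h\}$ we have $u-hv=o(h)$ and
\[
|\nabla(u-hv)|\le C\eta h\ell+C\sum_i1_{\{r_i\le2\rho\}}(h/r_i)^{m-1}.
\]
The square of the right side has integral at most $C\eta^2h^2\ell^2+CNh^m\lambda^{2-m}=o(h^2)$. Similarly $\int\gamma^4=o(h^2)$ on this region. By \eqref{log}, $v$ is bounded in $H^1$. By \eqref{dv}, the balls $B_{\lambda h}(p_i)$ contribute $o(1)$ to $Q(v)$. Hence $\int_{\{r\ge\lambda h\}}(\mathcal D-2)w=h^2(Q(v)+o(1))$.
\end{proof}

For an index $i$, let $\hat\mu_i=\mu_\bp-\frac\M N\beta_i\in\mathcal N$, and put
\[
\hat v_i=v_{\hat\mu_i},\qquad\Phi_i=w\,\hat v_i^{\,m}.
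\]
The function $\Phi_i$ depends only on the points $p_j$ with $j\ne i$.

\begin{prop}\label{force}
If $\bp\in\cU$ is a critical point of $\cA$, then $\Sigma(\bp)$ is minimal. For every $\bp\in\cU$,
\[
\nabla_{p_i}\cA=\frac{2\kappa}mh^m\big(\nabla\Phi_i(p_i)+o(1)\big).
\]
\end{prop}
\begin{proof}
\emph{Step 1: the multipliers.}
Let $\xi\in T_{p_i}P$ be a unit vector, and let $Z$ be the Killing field of $\Sp^m$ with $Z(p_i)=\xi$ and $\nabla Z(p_i)=0$. Put $\bar\chi=\chi(r_i/\rho)$ and $X=\bar\chi Z$, extended independently of $t$. On $\{r_i\le\rho\}$, $X$ is a Killing field of $\Sp^{m+1}$.

Move $p_i$ along the flow of $Z$ and keep the other points fixed. Consider two deformations of $\Sigma$: the family $\Sigma(\bp)$, and the images of $\Sigma$ under the flow of $X$. Both satisfy all the constraints $b_j=0$ for the moving configuration. So their normal velocities $V_1$ and $V_2$ satisfy $\int_{\Sigma'}\zeta_j(V_1-V_2)=0$ for every $j$. Since $WH=h^{-1}\sum a_j\cdot\zeta_j$, they give the same first variation of area:
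\begin{equation}\label{fv}
\xi\cdot\nabla_{p_i}\cA=\delta\Sigma(X)=-h^{-1}\int_{\Sigma'}(a_i\cdot\zeta_i)(X\cdot\nu).
\end{equation}
If $a_i\ne0$, take $\xi=a_i/|a_i|$. On the catenoid, $\int(\xi\cdot\zeta)(\xi\cdot\nu)<0$, so \eqref{fv} is not zero. This proves the first assertion.

\emph{Step 2: the first variation.}
We compute $\delta\Sigma(X)$ after subtracting $2\int_P\dv(wX)=0$. The region $r_i\le\rho$ contributes
\[
\int_{\Sigma'\cap\{r_i\le\rho\}}X(w)\cos^qt-2\int_{B_\rho(p_i)}X(w)=\frac{2\kappa}m\tau_i^m\,\partial_\xi w(p_i)+o(h^m).
\]
Here we used \eqref{neckarea} and $\int_{\{\lambda h\le r_i\le\rho\}}\gamma^2\le Ch^m(\ell^2\rho+\lambda^{2-m})$.

On the annulus $\rho\le r_i\le2\rho$ we have $\gamma\le Ch\ell$ and $|\nabla X|\le C/\rho$. Recall that $h^2\rho^{m-1}\asymp h^m$. By \eqref{dens}, the annulus contributes
\[
\int\Big((|\nabla u|^2-nu^2)\dv(wX)-2w\langle\nabla_{\nabla u}X,\nabla u\rangle\Big)dy+o(h^m).
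\]
The term containing $u^2$ is $o(h^m)$, because $u=\tau_i+o(h)$ and the integral of $\dv(wX)$ over the annulus is $O(\rho^m)$. In the other terms we use $\nabla u=h\nabla v+O(\eta h\ell)$ and freeze the coefficients at $p_i$. Up to $o(h^m)$, this leaves the Euclidean integral
\[
h^2w(p_i)\int\big(|\nabla v|^2\partial_\xi\bar\chi-2\,\partial_\xi v\,\nabla v\cdot\nabla\bar\chi\big)dx=2h^2w(p_i)\int\bar\chi\,\partial_\xi v\,\Delta_0v\,dx.
\]
By \eqref{log} and \eqref{dv}, $\Delta_0v=\kappa h^{m-2}v(p_i)^{m-1}\beta_i+O(\ell)$ on $B_{2\rho}(p_i)$. On this ball, $v$ is therefore the sum of a smooth radial function, a harmonic function, and a function with gradient $O(\ell\rho)$. The mean value property gives $\int\beta_i\,\partial_\xi v\,dx=\partial_\xi v(p_i)+O(\ell\rho)$. So the annulus contributes $2\kappa h^m(wv^{m-1}\partial_\xi v)(p_i)+o(h^m)$. In total,
\begin{equation}\label{fv2}
\delta\Sigma(X)=\frac{2\kappa}mh^m\big(\partial_\xi(wv^m)(p_i)+o(1)\big).
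\end{equation}

\emph{Step 3: removing the $i$-th neck.}
Let $z=\frac\M N\cG(v^{m-1}\beta_i)=-\Psi_{\hat\mu_i}(v)$. By \eqref{green}, $0\le z\le C\rho(1+r_i/\rho)^{2-m}$ and $|\nabla z|\le C$. Hence $\|z\|_{C^{0,1/4}}\le C\rho^{3/4}$, and Lemma \ref{macro}(2) gives $|v-\hat v_i|\le C\rho^{3/4}$. It follows that
\[
v-\hat v_i+z=\cG\big((n+1)(v-\hat v_i)-(v^{m-1}-\hat v_i^{\,m-1})\hat\mu_i\big)
\]
has gradient $O(\rho^{3/4}\ell)$. The functions $z(\rho x)/\rho$ subconverge in $C^1_{\rm loc}(\R^m)$ to a decaying function whose Laplacian is a multiple of $\beta$. Such a function is radial, so $\nabla z(p_i)=o(1)$. We may thus replace $v$ by $\hat v_i$ in \eqref{fv2}.
\end{proof}

\subsection{The maximum is interior}
\begin{prop}\label{max}
If $\theta$ is small enough, then for large $N$ the set $\cK$ is nonempty, and every maximum point $\bp$ of $\cA$ on $\cK$ lies in the interior of $\cK$. Moreover $\mu_\bp\to\mu_*$ as $N\to\infty$.
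\end{prop}
\begin{proof}
In this proof, $C_*$ and $c_*$ denote positive constants independent of both $N$ and $\theta$.

\emph{Step 1: the distribution of necks.}
The density $\mu_*$ is bounded and supported in $\{w\ge4w_0\}$. Divide a neighborhood of its support into small coordinate cells, and place in each cell a number of grid points proportional to its mass. This gives $N$ points in $\{w\ge w_0\}$, at mutual distances at least $c_*N^{-1/m}$, whose empirical measures converge to $\mu_*/\M$. Any $j+1$ of them have diameter at least
\[
c_*(j/N)^{1/m}\ge c_*(j/N)^{1/(m-1)}=c_*\theta^{-1}\rho\,j^{1/(m-1)}.
\]
For small $\theta$ this configuration lies in $\cK$. Compare a maximum point $\bp$ with it, using Lemma \ref{area}. Every weak limit $\mu$ of $\mu_\bp$ then has $J(\mu)\ge J(\mu_*)$ and mass $\M$. By Lemma \ref{macro}(3), $\mu_\bp\to\mu_*$. In particular $\hat v_i\to v_*$ uniformly, and uniformly in $i$.

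\emph{Step 2: an uncrowded position.}
Fix $i$, and let $y_0$ maximize $\Phi_i-\frac1{20}d(\cdot,p_i)$ on $P$. Since $\max\Phi_i\to1$ and $\operatorname{diam}P\le\pi$, we have $\Phi_i(y_0)\ge3/4$. Hence $w(y_0)\ge2w_0$. The triangle inequality gives $\Phi_i\le\Phi_i(y_0)+\frac1{20}d(\cdot,y_0)$, so
\[
\hat v_i\le\hat v_i(y_0)+C_*d(\cdot,y_0)\qquad\text{on }B_{c_*}(y_0)\subset\{w\ge w_0\}.
\]
For $2\delta\le c_*$, the function $f=\hat v_i(y_0)+2C_*\delta-\hat v_i$ is thus nonnegative on $B_{2\delta}(y_0)$. By \eqref{log} it satisfies $-\Delta f\ge c_*\hat\mu_i-C_*$. The Dirichlet Green function of this ball, with pole $y_0$, is at least $c_*\delta^{2-m}$ on $B_\delta(y_0)$ and has integral at most $C_*\delta^2$. Hence $f(y_0)\ge c_*\delta^{2-m}\hat\mu_i(B_\delta(y_0))-C_*\delta^2$, and
\begin{equation}\label{morrey}
\hat\mu_i(B_\delta(y_0))\le C_*\delta^{m-1}.
\end{equation}
Since $\hat\mu_i(P)\le\M$, this holds for all $\delta>0$ after enlarging $C_*$.

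Suppose $j\ge1$ of the points other than $p_i$ lie within distance $21\rho j^{1/(m-1)}$ of $y_0$. Then \eqref{morrey}, with $\delta=22\rho j^{1/(m-1)}$, gives $\M j/(2N)\le C_*(22\theta)^{m-1}j/N$. We fix $\theta$ so small that this is impossible. Let $\bp'$ be obtained from $\bp$ by replacing $p_i$ with $y_0$. Then $\bp'$ satisfies the $21$-spread inequality for every $I\ni i$, and so $\bp'\in\cK$.

\emph{Step 3: moving the neck.}
Suppose $y_0\ne p_i$. The function $\log w$ is concave along geodesics in $\{w>0\}$, so a minimizing geodesic from $p_i$ to $y_0$ stays in $\{w\ge w_0\}$. The balls $B_{5\rho}(p_j)$, $j\ne i$, are disjoint and contain neither endpoint. Replace each chord through one of them by a shortest arc on its boundary. The resulting path has length at most $2d(p_i,y_0)$.

As the $i$-th point moves along this path, the configuration stays in $\cU$. Indeed, for a pair $I\ni i$ the diameter is at least $5\rho$. For larger $I\ni i$ it is at least $20\rho(|I|-2)^{1/(m-1)}>4\rho(|I|-1)^{1/(m-1)}$. The function $\Phi_i$ does not change during the motion, so Proposition \ref{force} gives
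\[
\frac{\cA(\bp')-\cA(\bp)}{(2\kappa/m)h^m}=\Phi_i(y_0)-\Phi_i(p_i)+o(1)\,d(p_i,y_0)\ge\Big(\frac1{20}-o(1)\Big)d(p_i,y_0)>0.
\]
This contradicts maximality. Therefore $y_0=p_i$ for every $i$. By Step 2, $\bp$ is $21$-spread and $w(p_i)\ge2w_0$. Together with Step 1, this shows that all the inequalities defining $\cK$ are strict at $\bp$.
\end{proof}

\section{Topology of the minimal hypersurfaces}
Let $V_N$ be the complement in $\Sp^n$ of thin disjoint open tubular neighborhoods of $N$ principal orbits, and let $DV_N$ be its double. By construction, $\Sigma(\bp)$ is diffeomorphic to $DV_N$.

\begin{lem}\label{top}
$DV_N$ is diffeomorphic to $(\#^N\mathcal Y)\#(\#^{N-1}(S^1\times S^{n-1}))$.
\end{lem}
\begin{proof}
Compactly supported isotopies of $\{w>0\}\subset P$ lift to $\Sp^n$. So we may assume that the coordinate $y_{m+1}$ takes distinct values on the $N$ orbits. Its level sets in $\Sp^n$ are round spheres, which exhibit $V_N$ as an interior connected sum of $N$ copies of $V_1$. In the double, each of these $N-1$ spheres appears twice. Since $DV_N$ is orientable, it is $(\#^NDV_1)\#(\#^{N-1}(S^1\times S^{n-1}))$. Orientations cause no ambiguity, because a double has an orientation-reversing diffeomorphism.

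It remains to identify $DV_1$. If $s=0$, then $V_1$ is a disk. If $s=1$, then $V_1=D^{q+1}\times S^{n-q-1}$. In both cases $DV_1=\mathcal Y$.

Let $s\ge2$, so that $n\ge6$. Then $DV_1$ bounds the closure $U$ of the complement of $V_1\times[-\delta,\delta]$ in $\Sp^{n+1}$. This region consists of two balls joined along a thickening of $K=\prod S^{q_j}$. It is therefore homotopy equivalent to the suspension of $K$, which is $\bigvee_{I\ne\emptyset}S^{q_I+1}$. Since $2(q_I+1)<n+1$, these spheres can be represented by disjoint embedded spheres in the interior of $U$. Their normal bundles are stably trivial and have rank greater than the dimension of the base, so they are trivial.

Join tubular neighborhoods of these spheres along a tree of arcs. We obtain $U_0\subset\operatorname{Int}U$ with $\partial U_0=\mathcal Y$, and the inclusion is a homology isomorphism. Both $K\subset\Sp^n$ and the spheres in $U$ have codimension at least three. Hence $DV_1$ and $U\setminus\operatorname{Int}U_0$ are simply connected, as is $\mathcal Y$. By excision and duality, $U\setminus\operatorname{Int}U_0$ is an $h$-cobordism. It has dimension at least $7$, so it is a product \cite{Sm}.
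\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\bp$ be a maximum point as in Proposition \ref{max}, and put $\Sigma_N=\Sigma(\bp)$. It is embedded by Proposition \ref{solve} and minimal by Proposition \ref{force}. Lemma \ref{top} gives its diffeomorphism type. By Lemmas \ref{macro} and \ref{area},
\[
|\Sigma_N|=2|\Sp^n|-\big((1-\tfrac2m)\M+o(1)\big)h^2.
\]
The necks have total area $o(1)$ and the graphs tend to zero in $C^1$ on $\{r\ge\lambda h\}$. This gives the varifold convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $s=0$ and $N=k+1$. Only the finiteness of the symmetry group remains. For a small $c>0$, the set where the second fundamental form has norm at least $c/h$ contains all the waists and lies in $\bigcup\{r_i\le Ch\}$. The identity component of the symmetry group preserves each component of this set. It therefore moves each $p_i$ by $O(h)$. Since $\mu_*=n$, the points $p_i$ become dense in the equator. So the identity component lies in an arbitrarily small neighborhood of the identity of $SO(n+2)$, and is trivial for large $N$.
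\end{proof}

\section{Simply connected minimal hypersurfaces in $\Sp^5$ and $\Sp^7$}
In this section we prove Theorem \ref{D}. The notation is independent of that of Sections 2--5. Let $n=2p$, $l=k+1$ and $\alpha=\pi/(2l)$. Write points of $\Sp^{n+1}$ as $(x,y,z)\in\R^p\times\R^p\times\mathbb C$, and let $G=O(p)\times O(p)$. Consider the closed region
\[
T=\{|x|\ge|y|,\ |\operatorname{Im}z|\le\tan\alpha\,\operatorname{Re}z\}\subset\Sp^{n+1}.
\]
Let $T_1$ and $T_2$ be the parts of $\partial T$ where the first and the second inequality, respectively, is an equality. The set $\cB=T_1\cap T_2$ is smooth away from the orbit $\cB_0=\cB\cap\{z=0\}$ and the two points $z_\pm=(0,0,e^{\pm i\alpha})$.

Besides the standard regularity theory of perimeter minimizers and Allard's theorems \cite{Al}, we use Ilmanen's maximum principle \cite{Il}. It states that if the supports of two stationary integral $n$-varifolds in an $(n+1)$-manifold meet in an $\mathcal H^{n-2}$-null set, then they are disjoint.

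\subsection{The Plateau problem}
Orient $T_2$ as part of $\partial T$. Among sets $E\subset T$ of finite perimeter, minimize the mass of the current $S=\partial[E]-[T_2]$. Minimizers exist, and they are closed under unions and limits. We take the largest one, which is invariant under $G$ and under $z\mapsto\bar z$.

\begin{lem}\label{plat}
The set $\spt S\setminus\cB$ is a smooth stable minimal hypersurface in the interior of $T$. Along $\cB\setminus(\cB_0\cup\{z_\pm\})$, $S$ is a smooth hypersurface with boundary, of multiplicity one. Its density along $\cB_0$ is $1/(2l)$.
\end{lem}
\begin{proof}
The smooth part of $\partial T$ consists of three connected minimal hypersurfaces, one in $T_1$ and two in $T_2$. Suppose $\spt S$ touches one of them. Its tangent cone there is minimizing and lies in a half-space, so it is a plane of multiplicity one. Thus $S$ is a graph near that point. By the strong maximum principle it coincides locally with the face, and so contains the whole face. Using the symmetry $z\mapsto\bar z$, we find that the mass of $S$ is at least $\min(|T_1|,|T_2|)$.

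However, rounding the corner of $T_2$ along $\{z=0\}$ decreases its area. Also, $T_1$ is unstable. Indeed, at a point of the edge $\{x=y=0\}$ its tangent cone is the product of $\R$ with $\{|x|=|y|\}\subset\R^{2p}$. The latter cone is unstable, because $2p-2>(2p-3)^2/4$ for $p=2,3$. So an inward deformation decreases the area of $T_1$. This contradicts the minimality of $S$, and $\spt S$ misses the three faces.

Near a point of $\partial T\setminus\cB$, the current $\pm S$ is the boundary of a set minimizing perimeter among subsets of $T$. It therefore satisfies the usual density bounds. If $\spt S$ met the edge $\{z=0,\ |x|>|y|\}$, blowing up would give a nonempty minimizer in a convex wedge of angle less than $\pi$. By convexity it would minimize perimeter in all of $\R^{n+1}$. This is impossible, since a nonempty minimizer contained in a half-space is a half-space. The edge $\{x=y=0\}$ has dimension $1<n-2$. By the density bounds, $S$ is stationary across it, away from $z_\pm$. Ilmanen's theorem, applied to $S$ and $\{|x|=|y|\}$, shows that $\spt S\setminus\cB$ misses this edge too. Hence $S$ is locally area minimizing off $\cB$, and it is smooth there because $n+1\le7$.

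Near a point of $\cB\setminus\{z_\pm\}$ we pass to the three-dimensional orbit space, where the orbit volume is smooth and positive. In normal coordinates, $T/G$ is a convex polyhedral cone and $\cB/G$ consists of two of its boundary rays. A tangent cone of $S/G$ is minimizing, and its link consists of geodesic arcs joining these two rays. There is exactly one arc, since oppositely oriented sheets would contradict minimality. Off $\cB_0$ the cone is thus a half-plane, and Allard's boundary regularity theorem applies. On $\cB_0$ it is a planar sector of angle $2\alpha$, which has density $1/(2l)$.
\end{proof}

Let $e=(0,0,1)$, and let $\nu$ be the outer unit normal of $E$ along $S$.

\begin{lem}\label{star}
We have $\nu\cdot e>0$ on $\spt S\setminus\cB$. Projection along the meridians through $e$ is a $G$-equivariant homeomorphism from $\spt S$ onto $\{|x|\ge|y|\}\cap e^\perp\cap\Sp^{n+1}$.
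\end{lem}
\begin{proof}
The function $f=\nu\cdot e$ satisfies $\Delta f+|A|^2f=0$. Along the smooth part of $\cB$, the faces $T_1$ and $T_2$ meet orthogonally, and $E$ lies between $S$ and $T_2$. The projection of $e$ to the normal plane of $\cB$ points along $T_1$. Hence $f\ge0$ there.

Let $\chi$ be a cutoff function vanishing near $\cB_0\cup\{z_\pm\}$. The stability inequality for $\chi f^-$ gives
\[
n\int_S\chi^2(f^-)^2\le\int_S|\nabla\chi|^2(f^-)^2.
\]
The excluded set has codimension at least two in $S$, so logarithmic cutoffs make the right side tend to zero. Thus $f\ge0$. If $f$ vanished at an interior point, it would vanish on a whole component. That component would contain a meridian arc running into $e$, contrary to Lemma \ref{plat}. So $f>0$.

A meridian with $|x|>|y|$ runs through the interior of $T$ from $e$ to $T_2\setminus\cB$. It starts outside $E$ and ends inside $E$. Since $f>0$, it crosses $S$ exactly once. A meridian with $|x|=|y|$ meets $\spt S$ only at its single point of $\cB$. The projection is therefore a continuous bijection of compact sets.
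\end{proof}

\subsection{Reflection}
The isometries $(x,y,z)\mapsto(y,x,e^{\pm2i\alpha}\bar z)$ generate a group of order $2l$, and the images of $T$ have disjoint interiors. Let $\Sigma$ be the union of the $2l$ images of $\spt S$.

\begin{lem}\label{smooth}
$\Sigma$ is a smooth closed embedded minimal hypersurface.
\end{lem}
\begin{proof}
In the orbit space, the generators are half-turns about the two arcs of $\cB/G$, and they preserve the orbit volume. By Lemma \ref{plat} and Schwarz reflection, $\Sigma$ is smooth, embedded and minimal away from $\cB_0$ and the images of $z_\pm$. These sets have codimension at least two, so $\Sigma$ is stationary. Its density on $\cB_0$ is one. By Allard's theorem, it remains to show that the density at $z_+$ is one.

Use coordinates $(x,y,t)$ on the tangent space at $z_+$, with $\partial_t$ pointing towards $e$. A tangent cone of $S$ solves the same minimization problem in $\{|x|\ge|y|,\ t\ge0\}$. We apply to it the arguments of Lemma \ref{plat}. By instability it misses the face $\{|x|=|y|>0,\ t>0\}$, and by Ilmanen's theorem it misses the positive $t$-axis. If it touches the open face in $\{t=0\}$, it coincides with that face nearby. In either case it is, away from the origin, a smooth hypersurface with boundary and of multiplicity one.

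The corresponding tangent cone of $\Sigma$ is obtained from it by the reflection $(x,y,t)\mapsto(y,x,-t)$. Its link is thus a smooth closed embedded minimal hypersurface of $\Sp^n$, of multiplicity one. The link is connected by Frankel's theorem. By Lemma \ref{star}, the component $\nu_t$ of its unit normal is nonnegative on one half. The same holds on the other half, where the continuous normal is minus the reflected one.

Integrating $\Delta\nu_t+|A|^2\nu_t=0$ over the link gives $|A|^2\nu_t=0$. By the maximum principle, either $A\equiv0$ or $\nu_t\equiv0$. In the second case the cone is invariant under vertical translations and smooth away from the origin. In both cases it is a hyperplane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Lemma \ref{star}, $(\spt S)/G$ is a triangle with two sides in $\cB/G$ and one side in $\{y=0\}$. So $\Sigma/G$ is a $2l$-gon whose sides lie alternately in $\{x=0\}$ and $\{y=0\}$. The submanifolds $\Sigma\cap\{x=0\}$ and $\Sigma\cap\{y=0\}$ have codimension $p$. Their complement is the product of an open disk with $S^{p-1}\times S^{p-1}$, and each sphere factor bounds a disk in $\Sigma$. By general position, $\Sigma$ is $(p-1)$-connected.

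Let $\chi_0$ be the Euler characteristic of $S^{p-1}$. Counting the cells of the polygon shows that $\Sigma$ has Euler characteristic $\chi_0^2-2l\chi_0+2l$. This equals $2+2k$ for $p=2$ and $2-2k$ for $p=3$.

Let $p=2$. By Orlik--Raymond \cite{OR}, a closed simply connected $4$-manifold with an effective smooth action of the $2$-torus is diffeomorphic to a connected sum of copies of $S^4$, $\pm\mathbb{CP}^2$ and $S^2\times S^2$. A hypersurface of $\Sp^5$ is spin, so $\pm\mathbb{CP}^2$ does not occur in $\Sigma$.

Let $p=3$. By Smale \cite{Sm}, a closed $2$-connected $6$-manifold is diffeomorphic to $S^6$ or to a connected sum of copies of $S^3\times S^3$.

In both cases, the Euler characteristic shows that $\Sigma$ has exactly $k$ summands $S^p\times S^p$.
\end{proof}

\end{document}
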